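\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{letthm}{Theorem}
\renewcommand{\theletthm}{\Alph{letthm}}
\newtheorem{letcor}[letthm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\K{\mathbb{K}}
\def\cO{\mathcal{O}}
\def\cV{\mathcal{V}}
\def\cU{\mathcal{U}}
\def\cS{\mathcal{S}}
\def\cP{\mathcal{P}}
\def\cH{\mathcal{H}}
\def\cF{\mathcal{F}}
\def\cJ{\mathcal{J}}
\def\fra{\mathfrak{a}}
\def\frb{\mathfrak{b}}
\def\frd{\mathfrak{d}}
\def\frm{\mathfrak{m}}
\def\eps{\varepsilon}
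\def\om{\omega}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1}.}

\title[Singularities admitting non-invertible endomorphisms]{Weighted homogeneous singularities admitting non-invertible endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a weighted homogeneous singularity of klt type, of any dimension and not necessarily isolated, carries a homogeneous non-invertible finite self-map exactly when it is the quotient of a toric singularity by a finite group acting freely in codimension one.
We deduce that every projective variety of Fano type with a polarized endomorphism is such a quotient of a toric variety.
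\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A self-map with rich dynamics tends to force a rigid structure on the space where it lives. For singularities, two classes of maps have been studied from this point of view. The first one consists of contracting automorphisms. Favre and Ruggiero~\cite{FR} proved that a normal surface singularity carrying such a map is weighted homogeneous. They asked whether this persists in higher dimensions, and Morvan~\cite{Mor} showed that it does.

The second class consists of finite non-invertible maps, and it is far more restrictive. By a theorem of Wahl~\cite{Wah}, in dimension two these maps exist only on finite quotients of smooth, simple elliptic or cusp germs. In higher dimensions a $\Q$-Gorenstein isolated singularity with such a map is log canonical~\cite{BdFF,BH}, and further cohomological restrictions were found recently~\cite{KWY}. These results bound how bad the singularity can be, but they do not say what it is.

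\smallskip

In this paper we give a complete answer, in all dimensions, for singularities of klt type on which the two kinds of dynamics coexist. By a \emph{weighted homogeneous singularity} we mean a normal complex affine variety $Y=\Spec\bigoplus_{j\ge0}R_j$ with $R_0=\C$, endowed with its $\C^*$-action. It need not be smooth outside the vertex $0$. It is of \emph{klt type} if $(Y,\Delta)$ is klt for some boundary $\Delta$.

The basic examples are toric. If $Y$ is an affine toric variety with a fixed point, the map $z\mapsto z^q$ of the torus extends to a finite self-map of $Y$. It has many deformations, which in general preserve no toric structure: think of a general homogeneous polynomial map of $\C^n$. Further examples arise by taking finite quotients. Our main result says that no other singularity occurs.

\begin{letthm}\label{thm:A}
Let $Y$ be a weighted homogeneous singularity of klt type. The following are equivalent.
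\begin{enumerate}
\item There are a finite morphism $f:Y\to Y$ and an integer $q\ge2$ such that $f(t\cdot y)=t^q\cdot f(y)$ for all $t\in\C^*$.
\item $Y$ is the quotient of an affine toric variety by a finite group acting freely in codimension one.
\end{enumerate}
\end{letthm}

The heart of the matter is Theorem~\ref{thm:smooth}: if in addition $Y$ is factorial and its smooth locus is simply connected, then (a) forces $Y$ to be smooth. Thanks to Morvan's theorem, the hypothesis can be expressed without reference to a grading.

\begin{letcor}\label{cor:B}
Let $(Y,0)$ be a klt complex analytic germ, $g$ a contracting automorphism, and $f:(Y,0)\to(Y,0)$ a finite map such that $f\circ g=g^q\circ f$ for some $q\ge2$. Then $(Y,0)$ is a finite quotient of a toric singularity.
\end{letcor}

Applied to cones, Theorem~\ref{thm:A} has a global consequence. An endomorphism $f$ of a normal projective variety $X$ is \emph{polarized} if $f^*H\sim qH$ for an ample divisor $H$ and some $q\ge2$. The variety is of \emph{Fano type} if $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample for some boundary $\Delta$.

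\begin{letcor}\label{cor:C}
Let $X$ be a normal complex projective variety with a polarized endomorphism.
\begin{enumerate}
\item If $X$ is of Fano type, then it is the quotient of a projective toric variety by a finite group acting freely in codimension one.
\item If $X$ is $\Q$-factorial and klt, and its smooth locus is simply connected, then $X$ is toric.
\end{enumerate}
\end{letcor}

The expectation that such varieties are built from toric and abelian ones goes back to Fakhruddin~\cite{Fak}; see~\cite{MYY} for the singular setting. Part (b) contains the case of rationally connected manifolds, but our concern is with singular varieties, where the theory of minimal rational curves is not available. Toric characterizations in the literature include those for smooth rational surfaces~\cite{Nak} and smooth Fano threefolds~\cite{MZZ}, and those for maps that are unramified off a totally invariant divisor~\cite{HN,MZ,MYY}. Galois endomorphisms are studied in~\cite{JL}. For general maps, Yoshikawa obtained the Fano type and Calabi--Yau type properties in~\cite{Yos21,Yos26}. A static counterpart of our results, namely that a normal finite image of a smooth germ is a quotient singularity, was recently proved by Z.~Xu~\cite{ZXu}. We do not use it.

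\smallskip

The proof has two parts. Passing to a finite cover and to the Cox ring, we may assume that $Y$ is factorial with simply connected smooth locus $U$.

In the first part we remove the totally invariant structures of $f$. To a valuation fixed by $f$ we attach a larger fixed valuation, and we show that the latter is induced by a grading of $\cO(Y)$. Replacing $f$ by its initial form then enlarges the torus acting on $Y$. When this process stops, either $Y$ is smooth by induction, or the torus is one-dimensional and its weight is the only fixed valuation up to scaling.

In the second part we study the algebra of regular functions on the cotangent bundle $T^*U$. We show that it is finitely generated, and that its spectrum $Z$ is a symplectic variety. Its elements of negative weight have no non-trivial common zero on a general cotangent space: otherwise we would get an invariant web, and then a fibration of a variety of Picard number one. This forces the Lagrangian fibration $Z\to Y$ to be equidimensional, and it follows that the tangent sheaf of $Y$ is free.

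\smallskip

Several ideas are borrowed. Fixed valuations entered dynamics with Favre and Jonsson~\cite{FJ}. Our way of averaging valuations is inspired by Xu and Zhuang~\cite{XZ}, and our use of complements follows~\cite{Xu,BLX}. The boundaries $\Delta_k$ below come from the averaging construction of Fujino and Gongyo~\cite{FG}; compare also~\cite{Yos26}. Affine closures of cotangent bundles are studied as symplectic varieties by Fu and Liu~\cite{FL}. Webs were applied to endomorphisms by Hwang and Nakayama~\cite{HN}. The passage from isotropy to equidimensionality is modelled on Matsushita's theorem~\cite{Mat}.

\smallskip

Our arguments use the homogeneity of $f$ in an essential way, and they leave the following problem open.

\begin{question}
Let $(Y,0)$ be a klt germ with a finite superattracting self-map. Is it a finite quotient of a toric singularity?
\end{question}

\section{Admissible data}

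\subsection{Definition}

An action of a torus $T$ with character lattice $M$ on $Y=\Spec R$ is a grading $R=\bigoplus_{\chi\in M}R_\chi$. A \emph{homogeneous element} is a non-zero element of some $R_\chi$. The \emph{weight cone} is spanned by the weights of these elements.

\begin{defi}
An \emph{admissible data} is a triple $(Y,T,f)$ such that
\begin{enumerate}
\item $Y=\Spec R$ is a klt affine variety, $R$ is factorial, and the smooth locus $U$ of $Y$ is simply connected;
\item $T$ is a torus acting effectively on $Y$, $R_0=\C$, and the weight cone contains no line;
\item $f:Y\to Y$ is finite, and $f^*R_\chi\subset R_{q\chi}$ for some integer $q\ge2$ and all $\chi$.
\end{enumerate}
It is \emph{maximal} if $\dim T$ is maximal among all admissible data with the same $Y$.
\end{defi}

Replacing $f$ by an iterate preserves both properties, and we shall do so freely.

\begin{thm}\label{thm:smooth}
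If $(Y,T,f)$ is an admissible data, then $R$ is a polynomial ring.
\end{thm}

Equivalently, $Y$ is smooth at the vertex $0$. The variables can then be chosen homogeneous.

Write $n=\dim Y$ and $K=\Frac R$, and let $\frm$ be the ideal of $0$. Fix a primitive linear form $\deg:M\to\Z$ that is positive on the non-zero weights. The degree of $f$ is $d=q^n$. Let $\sigma$ be a homogeneous generator of the canonical module, and set
\[
J_k=f^{k*}\sigma/\sigma\in R,\qquad J=J_1 .
\]
For $g\in K$, define $e_i(g)\in K$ by writing the characteristic polynomial of $g$ over $f^{k*}K$ as $\sum_i(-1)^if^{k*}(e_i(g))X^{d^k-i}$. The integer $k$ will be clear from the context. We put $\Tr_k=e_1$ and $N_k=e_{d^k}$. If $g\in R_\chi$ then $e_i(g)\in R_{i\chi/q^k}$. The trace of a regular canonical form is regular, so $\Tr_k(J_k^{-1}R)\subset R$.

A prime divisor $D$ is \emph{totally invariant} if $f^{-k}(D)=D$ for some $k\ge1$. A finite set of prime divisors that is stable under taking preimages consists of totally invariant divisors.

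\subsection{Log discrepancies}

Valuations are real valued and trivial on $\C$. Let $L$ be a function field and $\theta$ a non-zero rational form of top degree. For a valuation $v$ of $L$ set $A_\theta(v)=A_X(v)+v(\ddiv\theta)$, where $X$ is any smooth projective model and $A_X$ is the log discrepancy. We use the following standard facts, see~\cite{JM,BdFFU,Tem}.

\begin{itemize}
\item[(L1)] $A_\theta$ is lower semicontinuous. Its value is unchanged when $v$ is extended to a finite extension of $L$.
\item[(L2)] For a valuation $w$ of $L(z)$ one has $A_{\theta\wedge dz/z}(w)\ge A_\theta(w|_L)$, with equality if $w$ is invariant under the scalings of $z$.
\item[(L3)] Let $v$ be quasi-monomial, that is, Abhyankar. The module spanned over its valuation ring by all $dg/g$ is called the \emph{log lattice}. It has the basis $dy_i/y_i$ whenever $(y_i)$ is a transcendence basis whose initial forms are algebraically independent. It is compatible with finite extensions. It defines the \emph{log order} of rational forms and vector fields, and the log order of $\theta$ is $A_\theta(v)$.
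\end{itemize}

We also need the following result of C.~Xu. For a graded sequence of ideals write $v(\fra_\bullet)=\inf_m v(\fra_m)/m$ and $\lct(\fra_\bullet)=\sup_m m\lct(\fra_m)$.

\begin{thm}[{\cite[Theorem 1.1]{Xu}}]\label{thm:xu}
Let $(X,\Delta)$ be a klt pair, and suppose $\lct(\fra_\bullet)<\infty$. Then there is a quasi-monomial valuation $v$ centered on $X$ with $v(\fra_\bullet)=1$ and $A_{X,\Delta}(v)=\lct(\fra_\bullet)$.
\end{thm}

\subsection{The action on valuations}

Set $A=A_\sigma$. A valuation of $K$ is $T$-invariant when $v(\sum g_\chi)=\min v(g_\chi)$. Every valuation agrees on homogeneous elements with a unique $T$-invariant one, its \emph{invariant part}. Taking the invariant part preserves quasi-monomiality, and by (L2) it does not increase $A$.

A linear form $\xi:M\to\R$ defines a \emph{weight valuation}, equal to $\xi(\chi)$ on $R_\chi\setminus\{0\}$. It can be added to any $T$-invariant valuation $v$, and $A(v+\xi)=A(v)+\xi(\sigma)$, where $\xi$ is evaluated on the weight of $\sigma$. In particular $\deg\sigma>0$, so $J$ is not a unit.

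Let $\cV$ be the set of $T$-invariant valuations that are non-negative on $R$ and have $A(v)<\infty$. We give it the topology of pointwise convergence. Inequalities such as $v\ge\varphi$ are always tested on homogeneous elements of $R$. By Izumi's inequality on klt germs~\cite{Li}, there is $C_0$ such that
\begin{equation}\label{eq:izumi}
v(g)\le C_0\,A(v)\deg g
\end{equation}
for all $v\in\cV$ and all homogeneous $g$. Hence the sets $\{A\le C\}\subset\cV$ are compact.

Define $F:\cV\to\cV$ by $(Fv)(g)=q^{-1}v(f^*g)$. This map is continuous and surjective, with finite fibres. By (L1),
\begin{equation}\label{eq:jac}
q^kA(F^kv)=A(v)+v(J_k).
\end{equation}
The preimages $u$ of $v$ under $F^k$ have local degrees $m_u$ with sum $d^k$, and
\begin{equation}\label{eq:norm}
v(N_kg)=q^{-k}\sum_u m_u\,u(g),\qquad \min_u u(g)=q^k\min_{i\ge1}\frac{v(e_i(g))}{i}.
\end{equation}

\section{Fixed valuations}

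The goal of this section is the following result.

\begin{thm}\label{thm:fixed}
Suppose $(Y,T,f)$ is a maximal admissible data. Then every $v\in\cV$ such that $Fv=v$ is a weight valuation.
\end{thm}

\subsection{Construction of fixed points}

\begin{lem}\label{lem:rigid}
Let $\cU\subset\cV$ be defined by a family of inequalities $v(g)\ge\varphi(g)$. If $F(\cU)\subset\cU$ or $F^{-1}(\cU)\subset\cU$, then $F^{-1}(\cU)=\cU$.
\end{lem}

\begin{proof}
We may assume $\cU\neq\emptyset$. The set $\cU'=F^{-1}(\cU)$ is defined by inequalities of the same kind, and one of $\cU$, $\cU'$ contains the other. For $t>0$ consider the $\frm$-primary ideal
\[
\fra_t=\{g:\ (v+\deg)(g)\ge t\text{ for all }v\in\cU\},
\]
and define $\fra'_t$ similarly from $\cU'$. We have $f^*\fra_t\subset\fra'_{qt}$. Conversely, if $g\in\fra'_{qt}$ then $e_i(g)\in\fra_{it}$ by~\eqref{eq:norm}, so $g^{d!}$ is integral over $f^*\fra_{d!t}\cdot R$. Pulling back multiplies multiplicities by $d=q^n$. Hence $\fra_\bullet$ and $\fra'_\bullet$ have the same asymptotic multiplicity. By~\cite[Theorem 3.8]{LM}, the colengths of $\fra_t$ and $\fra'_t$ differ by $o(t^n)$.

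Suppose $u$ lies in the larger set but not in the smaller one. Choose a homogeneous $h$ and $\beta\in\R$ with $(u+\deg)(h)<\beta\le(v+\deg)(h)$ for all $v$ in the smaller set. For $t=i\beta$, the space $h^i\bigoplus_{\deg\chi\le\eps i}R_\chi$ lies in the ideal attached to the smaller set. If $\eps>0$ is small, it meets the other ideal only in $0$, by~\eqref{eq:izumi}. Its dimension grows like $i^n$, a contradiction.
\end{proof}

The second half of this proof is a version of Rees' theorem for filtrations, compare~\cite{BLQ}.

As a first consequence, \emph{a fixed point $v$ is its only preimage}. Indeed any preimage $u$ satisfies $u\ge v$ by the lemma. Moreover $u=v$ on $f^*R$, and every $g$ divides $f^*N_1g$.

In the next two statements, $Y^\circ$ is either $Y$ or $Y\setminus\{0\}$, and $\cV^\circ$ is the set of $v\in\cV$ whose center meets $Y^\circ$. It is closed, and $F^{-1}(\cV^\circ)=\cV^\circ$. A \emph{measure} is a Radon probability measure $\mu$ on some $\cV^\circ\cap\{A\le C\}$, and we set $\varphi_\mu(g)=\int v(g)\,d\mu(v)$. We say $\mu$ is \emph{centered} if some point of $Y^\circ$ lies on the center of $\mu$-almost every $v$. When $Y^\circ=Y$ the vertex is such a point.

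\begin{lem}\label{lem:bary}
If $\mu$ is centered, there is a quasi-monomial $w\in\cV^\circ$ such that $w\ge\varphi_\mu$ and $A(w)\le\int A\,d\mu$.
\end{lem}

\begin{proof}
If $\varphi_\mu=0$, take the trivial valuation. Otherwise let $\fra_m$ be generated by the homogeneous $g$ with $\varphi_\mu(g)\ge m$. These ideals form a graded sequence. Pick finitely many such generators $g_i$ of $\fra_m$. The summation formula for multiplier ideals~\cite{Tak,JMi} reads
\[
\cJ(\fra_m^s)=\sum_{s_i\ge0,\ \sum s_i=s}\cJ\Big(\prod g_i^{s_i}\Big).
\]
Let $y\in Y^\circ$ lie on almost all centers. If $s<\lct_y(\fra_m)$, one of the summands is trivial at $y$. Then $\sum s_iv(g_i)\le A(v)$ for almost every $v$, and integrating gives $sm\le\int A\,d\mu$. Thus $\lct(\fra_\bullet)\le\int A\,d\mu$ on $Y^\circ$. Take for $w$ the invariant part of the valuation given by Theorem~\ref{thm:xu}.
\end{proof}

\begin{prop}\label{prop:fixedpoint}
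Let $\mu_0$ be an $F$-invariant measure, and $\alpha=\int A\,d\mu_0$. Write $\cS(\varphi)=\{v\in\cV^\circ: v\ge\varphi,\ A(v)\le\alpha\}$. Suppose that $\mu_0$ and all invariant measures on $\cS(\varphi_{\mu_0})$ are centered.

Then there is $w\in\cS(\varphi_{\mu_0})$ such that $Fw=w$ and $A(w)=\alpha$. Moreover $F^{-1}(\cS(w))\subset\cS(w)$, and every backward orbit in $\cS(w)$ accumulates at $w$.
\end{prop}

\begin{proof}
By~\eqref{eq:jac} we have $\varphi_{\mu_0}(J)=(q-1)\alpha$. Let $\mu$ be either $\mu_0$ or an invariant measure on $\cS(\varphi_{\mu_0})$. The set $\cS(\varphi_\mu)$ is compact, and it is non-empty by Lemma~\ref{lem:bary}. Suppose $Fu\in\cS(\varphi_\mu)$. The set $\{v\ge\varphi_\mu\}$ is forward invariant, so $u\ge\varphi_\mu$ by Lemma~\ref{lem:rigid}. Therefore $A(u)=qA(Fu)-u(J)\le\alpha$. Thus $\cS(\varphi_\mu)$ is backward invariant, and averaging along a backward orbit produces an invariant measure on it.

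By compactness and Zorn's lemma, we can choose an invariant measure $\mu$ on $\cS(\varphi_{\mu_0})$ for which $\varphi_\mu$ is maximal. Let $\nu$ be any invariant measure on $\cS(\varphi_\mu)$. Then $\varphi_\nu\ge\varphi_\mu$, so equality holds, and every point of the support of $\nu$ equals $\varphi_\mu$. Hence $\varphi_\mu$ is a fixed valuation $w$, and the Dirac mass at $w$ is the only invariant measure on $\cS(w)$. This gives the statement on backward orbits. Finally $(q-1)A(w)=w(J)\ge(q-1)\alpha$.
\end{proof}

\subsection{A continuity estimate}

\begin{lem}\label{lem:cont}
Let $w\in\cV$ be non-trivial and quasi-monomial, and let $\eps>0$. There are $\delta>0$ and a neighborhood of $w$ with the following property. Every quasi-monomial $u$ in this neighborhood with $A(u)\le A(w)+\delta$ satisfies $u\le w+\eps\deg$.
\end{lem}

\begin{proof}
Choose a smooth projective model $Y'$ of $K$ and a simple normal crossing divisor $D_1+\dots+D_r$ such that $w$ is monomial along a component $S$ of $\bigcap D_i$, with rationally independent weights. Choose a divisor $L$ such that the elements of $R$ of degree $m$ are sections of $mL$. If $u$ is close to $w$, then its center lies in $S$, and its values on $D_i$, $L$ and $\ddiv\sigma$ are close to those of $w$. Hence $\beta:=A_{Y'}(u)-\sum u(D_i)\le2\delta$.

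Let $(z_1,\dots,z_r,t_1,\dots,t_{n-r})$ be local coordinates at a closed point $x$ of the center of $u$, with $D_i=\{z_i=0\}$. The forms $dz_i/z_i$ and $dt_j$ lie in the log lattice of $u$, and their wedge product has log order $\beta$. By Cramer's rule, $z_i\partial_{z_i}$ and $\partial_{t_j}$ decrease $u$ by at most $\beta$.

Let $g$ be homogeneous of degree $m$, and let $\tilde g$ be its local expression as a section of $mL$. Let $z^a$ be its $w$-leading monomial. Then $|a|\le Cm$ by~\eqref{eq:izumi}. The coefficient of $z^a$ is a non-zero section of $(mL-\sum a_iD_i)|_S$, so its multiplicity at $x$ is at most $Cm$. Here $C$ is independent of $g$ and $x$. Thus $\partial_z^a\partial_t^b\tilde g$ is a unit at $x$ for some $|b|\le Cm$, whence
\[
u(\tilde g)\le\sum a_iu(D_i)+2Cm\beta .
\]
Since $w(\tilde g)=\sum a_iw(D_i)$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fixed}}

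We may assume $v$ is non-trivial. Apply Proposition~\ref{prop:fixedpoint} with $Y^\circ=Y$ to the Dirac mass at $v$. We get a fixed point $w\ge v$ with $A(w)=A(v)$, and hence $w(J)=v(J)$. In the first three steps we show that $w$ is a weight valuation. In the fourth we show that $v=w$.

\step{1} \emph{The valuation $w$ is quasi-monomial.}

Set $\Delta_k=d^{-k}\ddiv(N_kJ_k)$. It has degree $(1-q^{-k})\deg\sigma$. By~\eqref{eq:jac} and~\eqref{eq:norm},
\begin{equation}\label{eq:Delta}
A(u)-u(\Delta_k)=q^{-k}d^{-k}\sum_{F^ku'=u}m_{u'}A(u').
\end{equation}
So $(Y,\Delta_k)$ is klt, and the left hand side tends to $0$ for every $u\in\cS(w)$.

Let $X=\Proj R$ for the grading by $\deg$, with its orbifold boundary $B$, and let $B_k$ be the divisor induced by $\Delta_k$. The pairs $(X,B+B_k)$ are klt log Fano. Let $\Sigma$ be the set of restrictions to $\C(X)$ of the quasi-monomial elements of $\cS(w)$. Then $A_{X,B+B_k}\to0$ on $\Sigma$. We claim that there is a single lc pair $(X,B+\Gamma)$ whose log discrepancy vanishes on $\Sigma$.

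We first treat finitely many $u_i\in\Sigma$, following~\cite[\S3]{BLX}. On a cone of monomial valuations having $u_i$ in its interior, the functions $A_{X,B+B_k}$ are convex and lie between $0$ and $A_{X,B}$. So they are uniformly Lipschitz near $u_i$. Let $\eps>0$. By Diophantine approximation~\cite[Lemma 2.7]{LX}, $u_i$ is a non-negative combination of divisorial valuations $\ord_{E_{ij}}$ of this cone such that $A_{X,B+B_k}(E_{ij})<\eps$ for $k\gg0$.

By~\cite{BCHM} we can extract the $E_{ij}$ on a $\Q$-factorial variety $X'$ of Fano type. Let $E$ be their sum and $B'$ the strict transform of $B$. The pair $(X',B'+(1-\eps)E)$ has a $\Q$-complement: its boundary can be increased to an lc Calabi--Yau one. If $\eps$ is small in terms of $(X,B)$, the same holds for $(X',B'+E)$, see~\cite[\S3]{BLX}. By Birkar's theorem~\cite[Theorem 1.7]{Bir}, the complement can be chosen of an index $N$ depending only on $(X,B)$. We obtain $\Gamma\in\frac1N|-N(K_X+B)|$ such that $(X,B+\Gamma)$ is lc with log discrepancy zero at the $E_{ij}$, hence at the $u_i$ by convexity.

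Now each condition $u(\Gamma)\ge A_{X,B}(u)$, with $u\in\Sigma$, defines a linear subspace of this fixed linear system. Finitely many of them imply all the others, and the claim follows.

The lc places of $(X,B+\Gamma)$ are monomial on a log resolution, so the closure of $\Sigma$ consists of quasi-monomial valuations. By Lemma~\ref{lem:bary}, $\cS(w)$ contains a quasi-monomial valuation. Its backward orbits are quasi-monomial and accumulate at $w$. Hence $w|_{\C(X)}$ is quasi-monomial, and so is $w$.

\step{2} \emph{We have $\cS(w)=\{w\}$.}

Let $u\in\cS(w)$ be quasi-monomial, and suppose $u(g)>w(g)+\eps\deg g$ for some $g$ and $\eps>0$. Any preimage of $u$ under $F^k$ satisfies the same inequality for $f^{k*}g$. As backward orbits accumulate at $w$, this contradicts Lemma~\ref{lem:cont}. So $u=w$. An arbitrary element of $\cS(w)$ is dominated by a quasi-monomial one, by Lemma~\ref{lem:bary}, and therefore also equals $w$.

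The compact sets $\{u\ge w,\ A(u)\le A(w)+\delta\}$ thus shrink to $\{w\}$ as $\delta\to0$. By Lemma~\ref{lem:cont}, for every $\eps>0$ there is $\delta>0$ such that, for quasi-monomial $u\in\cV$,
\begin{equation}\label{eq:modulus}
u\ge w,\ A(u)\le A(w)+\delta\ \Longrightarrow\ A(u)\ge A(w),\ u\le w+\eps\deg .
\end{equation}

\step{3} \emph{The valuation $w$ is a weight valuation.}

Choose homogeneous $y_1,\dots,y_n$ with algebraically independent $w$-initial forms, and set $\eta=\sum w(y_i)\,y_i\partial_{y_i}$. This rational vector field is $T$-invariant. On the graded ring of $w$ it induces the Euler derivation, which multiplies by $s$ in degree $s$. The same holds for the derivation $\eta_k$ of $K$ defined by $\eta_k(f^{k*}g)=q^kf^{k*}(\eta g)$, since it is obtained in the same way from the $f^{k*}y_i$.

So $\eta_1-\eta$ has log order at least some $\gamma>0$. Then $\eta_{k+1}-\eta_k$ has log order at least $q^k\gamma$, and
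\begin{equation}\label{eq:gap}
w(\eta_kg-\eta g)\ge w(g)+\gamma\qquad\text{for all }k\text{ and all }g\in K.
\end{equation}
Choose a homogeneous $c$ such that $c\eta(R)\subset R$. We claim that for $k\gg0$ there is a homogeneous $h\in J_k^{-1}R$ such that
\begin{equation}\label{eq:split}
\Tr_k(ch)=1,\qquad w(ch)\ge-\gamma/2 .
\end{equation}
This is an analogue for $f$ of strong $F$-regularity.

Put $\Theta=nd^{-k}\ddiv(N_kc)$ and $t=A(w)-q^{-k}(nw(c)+\gamma/2)$. Since $w$ is its only preimage, $w(\Theta)=nq^{-k}w(c)$. By~\eqref{eq:izumi} we have $u(\Theta)=O(q^{-k})A(u)$ uniformly in $u$. So for $k\gg0$ the pair $(Y,\Theta)$ is klt, and $t>0$. Choose $\eps$ with $n\eps\deg c<\gamma/2$, and $\delta$ as in~\eqref{eq:modulus}. For $k\gg0$, every quasi-monomial $u\ge w$ satisfies $A(u)-u(\Theta)>t$. Indeed this follows from~\eqref{eq:modulus} if $A(u)\le A(w)+\delta$, and from the uniform bound otherwise. Let $\fra_m=\{g\in R:w(g)\ge m\}$. By Theorem~\ref{thm:xu}, the triple $(Y,\Theta,\fra_m^{t/m})$ is klt for some $m$.

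Let $\widehat Y$ be the Galois closure of $f^k$, and $\widehat K$ its function field. We pull back $\sigma$, $\Theta$ and $\fra_m$ from the target of $f^k$, and we view $c$ as a function on its source. Let $\frd$ be the ideal of $\widehat Y$ generated by the conjugates $c_i$ of $c$. Denote by $\cJ_s$ the multiplier module of $\frd^s\fra_m^{t/m}$. It consists of the canonical forms $\theta$ such that $A_\theta(E)>s\ord_E\frd+\frac tm\ord_E\fra_m$ for all divisors $E$ over $\widehat Y$. As $n\ord_E\frd\le\ord_E\Theta$, we have $\sigma\in\cJ_n$.

Skoda's theorem gives $\cJ_n=\frd\,\cJ_{n-1}$. (The proof of~\cite[Theorem 9.6.21]{Laz}, by a Koszul complex and local vanishing, applies to multiplier modules on any normal variety.) Thus $1=\sum c_ih_i$ with $h_i\sigma\in\cJ_{n-1}$. Let $\hat w$ be any extension to $\widehat K$ of the valuation $w$ of the target. It restricts to $q^{-k}w$ on the source, and $\hat w(c_i)=q^{-k}w(c)$ for all $i$. Hence
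\[
\hat w(h_i)\ge(n-1)q^{-k}w(c)+t-A(w)=-q^{-k}(w(c)+\gamma/2).
\]
Apply to each $h_i$ a Galois automorphism sending $c_i$ to $c$, add up the results, and take the trace from $\widehat K$ to the source. We get $h\in J_k^{-1}R$ such that $w(ch)\ge-\gamma/2$ and $\Tr_k(ch)$ is a non-zero constant. Rescaling and taking a homogeneous component gives~\eqref{eq:split}.

Now define
\[
\partial(g)=q^{-k}\Tr_k\big(h\cdot c\eta(f^{k*}g)\big).
\]
This is a $T$-invariant derivation of $R$. If $\eta$ is replaced by $\eta_k$ in this formula, the result is $\eta(g)$. Since $w(\Tr_kx)\ge q^{-k}w(x)$, the estimates~\eqref{eq:gap} and~\eqref{eq:split} give $w(\partial g-\eta g)>w(g)$. So $\partial$ induces the Euler derivation on the graded ring of $w$.

It follows that $\partial$ is diagonalizable on each finite dimensional space $R_\chi$, and that its eigenspaces split the filtration defined by $w$. Thus $R$ is graded by a finitely generated subgroup $M'\subset M\times\R$, and it is identified with the graded ring of $w$. The map induced by $f^*$ on this graded ring multiplies $M'$-weights by $q$. It is finite: by~\eqref{eq:norm}, the characteristic polynomial of $g$ induces a monic equation for its initial form. We have found an admissible data whose torus has character lattice $M'$. By maximality $M'\to M$ is an isomorphism, so $w$ is a weight valuation.

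\step{4} \emph{We have $v=w$.}

The $T$-invariant valuation $u=v-w$ is non-positive on $R\setminus\{0\}$. Consider the graded subalgebra $R'=\{g\in R:u(g)\ge0\}$. It is stable under $f^*$ and contains every $J_k$. It contains all factors of its non-zero elements. It also contains every element of $R$ that is algebraic over $K'=\Frac R'$, because $u$ is trivial on $K'$. We must show $R'=R$.

Let $L_k=K'\cdot f^{k*}K$. The finite map $Y\to\Spec(R\cap L_k)$ is \'etale in codimension one. Indeed it can only ramify along $\{z=0\}$ for a prime factor $z$ of $J_k$, and such a $z$ lies in $R\cap L_k$. As $U$ is simply connected, this map is Galois. Its group $\Gamma_k$ commutes with $T$. It fixes $R'$ and $f^{k*}\sigma$, hence also $\sigma$.

The increasing union $\Gamma=\bigcup\Gamma_k$ is a torsion subgroup of the linear algebraic group of graded automorphisms of $R$. By the Jordan--Schur theorem it is virtually abelian. So the identity component $S$ of its Zariski closure is a torus.

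Let $\tau$ and $\tau'$ be the transcendence degrees of $R'$ and $R^\Gamma$. In a fixed affine embedding, $f^k$ is given by polynomials of degree $O(q^k)$. We apply B\'ezout's theorem twice. First, on a fixed $\tau$-dimensional subvariety of $Y$ dominating a model of $K'$, it gives
\[
[L_k:f^{k*}K]\le[K':f^{k*}K']=O(q^{k\tau}).
\]
Hence $|\Gamma_k|\ge C^{-1}q^{k(n-\tau)}$. Second, a general $\Gamma_k$-orbit lies in a fibre of $f^k$ and in a general fibre of $Y\to\Spec R^\Gamma$. Hence $|\Gamma_k|=O(q^{k(n-\tau')})$. Therefore $\tau'\le\tau$. So $R^S$ is algebraic over $K'$, that is, $R^S=R'$.

In particular no product of $S$-eigenfunctions of non-zero weights is invariant, so the cone of $S$-weights contains no line. If $S$ were non-trivial, one of its non-trivial one-parameter subgroups would have non-negative weights on $R$. As $S$ fixes $\sigma$, the associated valuation would have log discrepancy $0$. This is impossible on a klt variety. Hence $S$ is trivial and $R'=R$. \qed

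\subsection{Two consequences}

We keep assuming that $(Y,T,f)$ is maximal.

\begin{cor}\label{cor:nodiv}
No divisorial valuation $\bar v$ of the invariant field $K^T$ satisfies $\bar v\circ f^*=q\bar v$.
\end{cor}

\begin{proof}
Extend $\bar v$ to a $T$-invariant valuation $v$. After adding a multiple of $\deg$ we have $v\in\cV$. Then $Fv=v+\xi$ for some weight valuation $\xi$. For $\chi$ in the weight cone, the number $\inf\{v(g)/m:g\in R_{m\chi},\ m\ge1\}$ is unchanged when $v$ is replaced by $Fv$, because $f^*$ is finite on $\bigoplus_mR_{m\chi}$. So $\xi=0$, contradicting Theorem~\ref{thm:fixed}.
\end{proof}

\begin{cor}\label{cor:backward}
Suppose $T=\C^*$. Let $v\in\cV$ satisfy $v(\frm)=0$, and let $g$ be homogeneous. As $u$ ranges over the iterated preimages of $v$, we have $\inf u(g)=0$. If $v$ is non-trivial, we also have $\sup\,(A(u)-u(g))=+\infty$.
\end{cor}

\begin{proof}
Suppose $u(g)\ge\eps>0$ for all $u\in\bigcup_{k\ge0}F^{-k}(v)$, and let $\varphi$ be the infimum of these valuations. By~\eqref{eq:norm}, the set $\{u\in\cV:u\ge\varphi\}$ is backward invariant. By Lemma~\ref{lem:rigid} it is forward invariant, so $(F^kv)(g)\ge\eps$ for all $k$. Moreover $A(F^kv)$ is bounded, by~\eqref{eq:izumi} and~\eqref{eq:jac}. Take $Y^\circ=Y\setminus\{0\}$. Averaging along the forward orbit gives an invariant measure on valuations centered in $\{g=0\}$.

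Let $W\subset\{g=0\}$ be minimal among the closed sets containing almost all centers, for some measure invariant under an iterate of $F$. Let $\mu$ be any such measure for $W$. We claim that almost every center equals $W$. Choose a minimal closed $W'\subset W$ that contains the center with positive probability. Having center inside a given proper closed subset of $W'$ is an open condition of measure zero. As $\mu$ is Radon, the set of valuations with center exactly $W'$ has positive measure. By Poincar\'e recurrence $W'$ is periodic, so the restriction of $\mu$ to this set is invariant under an iterate. Hence $W'=W$, which proves the claim.

Replace $f$ by an iterate, and let $\mu_0$ be an invariant measure as above. All elements of $\cS(\varphi_{\mu_0})$ are centered in $W$, so the claim shows that Proposition~\ref{prop:fixedpoint} applies. It yields a non-trivial fixed valuation $w$ with $w(\frm)=0$. This is not a multiple of $\deg$, contradicting Theorem~\ref{thm:fixed}.

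Now let $v$ be non-trivial. If $F^ku'=v$, then $v(h)=q^{-k}u'(f^{k*}h)\le C_0A(u')\deg h$ for all $h$. So $A(u')\ge A_0$ for a constant $A_0>0$. Given $l$, the first part provides such a $u'$ with $u'(N_l(gJ_l))<q^{-l}$. If $F^lu=u'$, then $u(gJ_l)<1$ by~\eqref{eq:norm}, and $A(u)-u(g)>q^lA_0-1$ by~\eqref{eq:jac}.
\end{proof}

\section{Reduction to a one-dimensional torus}

\subsection{Invariant families of subvarieties}

\begin{lem}\label{lem:web}
Let $f$ be an endomorphism of a normal projective variety $X$ with $f^*H\sim qH$, where $H$ is very ample. Let $\cH$ be the normalization of a closed irreducible subvariety of the Chow variety. Suppose its general members are reduced and irreducible of dimension $k$, cover a dense subset of $X$, and are mapped by $f$ onto members of $\cH$.

Then $f$ induces an endomorphism of $\cH$ that multiplies an ample numerical class by $q$, and $\dim\cH=\dim X-k$.
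\end{lem}

\begin{proof}
All members have the same degree, so $f$ has degree $q^k$ on a general one. Resolve the induced rational self-map of $\cH$ by morphisms $a,b:S\to\cH$, with $S$ smooth and $a$ birational. Let $L_a,L_b\subset S\times X$ be the two families. Then $(\mathrm{id}\times f)_*L_a=q^kL_b$. The Chow polarization $\Lambda$ satisfies $a^*\Lambda\equiv\mathrm{pr}_{S*}(L_a\cdot H^{k+1})$, and similarly for $b$. The projection formula gives $b^*\Lambda\equiv q\,a^*\Lambda$.

So $b$ factors through $a$, and the resulting endomorphism has degree $q^{\dim\cH}$. As $\deg f=q^{\dim X}$, at most $q^{\dim X-k}$ members are mapped onto a general one. Hence $\dim\cH\le\dim X-k$. The reverse inequality holds for any covering family.
\end{proof}

\subsection{Splitting}

\begin{prop}\label{prop:reduction}
Assume Theorem~\ref{thm:smooth} in dimensions less than $n$. Let $(Y,T,f)$ be a maximal admissible data of dimension $n$. If $\dim T\ge2$, or if some $T$-stable prime divisor is totally invariant, then $R$ is a polynomial ring.
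\end{prop}

\begin{proof}
For a proper face $\tau$ of the weight cone, set $R_\tau=\bigoplus_{\chi\in\tau}R_\chi$. We first check that it is a polynomial ring. It is the degree zero part of a non-negative grading of $R$. So it contains the factors of its non-zero elements, and its fraction field is algebraically closed in $K$. In particular it is factorial. It has rational singularities by Boutot's theorem, so it is klt.

No divisor of $Y$ is mapped into a subset of codimension two of $\Spec R_\tau$. Hence a cover of $\Spec R_\tau$ that is \'etale in codimension one splits over $Y$, and is therefore trivial. The smooth locus has finite fundamental group by~\cite{Bra}, so it is simply connected. Thus $f$ induces an admissible data on $\Spec R_\tau$, and the induction hypothesis applies.

Suppose the $T$-stable prime divisor $\{z=0\}$ is totally invariant. After iterating, $f^*z$ is a constant multiple of $z^q$. So $\ord_z$ is a weight valuation, by Theorem~\ref{thm:fixed}. This means $R=R_\tau[z]$ for a proper face $\tau$, and we are done. From now on there is no such divisor, and $\dim T\ge2$.

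\smallskip

Choose a facet $\tau_1$ and an extremal ray $\tau_2\not\subset\tau_1$. Pick sufficiently divisible weights $\chi_1$ and $\chi_2$ in their relative interiors. Then $\chi_3=\chi_1+\chi_2$ is interior to the weight cone. Let $(B_i,H_i)$ be the polarized variety $\Proj\bigoplus_mR_{m\chi_i}$. Let $B$ be the normalization of the closure of the image of $Y$ in $B_1\times B_2\times B_3$. Its function field is $K^T$, and $f$ induces compatible polarized endomorphisms of $B$ and of the $B_i$.

The inclusion $R_{\chi_1}R_{\chi_2}\subset R_{\chi_3}$ defines an effective divisor $E\sim H_3-H_1-H_2$ on $B$ with $f^*E=qE$. Corollary~\ref{cor:nodiv}, applied to an iterate, gives $E=0$. Hence $H_1+H_2$ is ample on $B$, and $B\to B_1\times B_2$ is finite.

Both maps $B\to B_i$ have irreducible general fibres. The images in $B_2$ of the general fibres of $B\to B_1$ form a family $\cH$ as in Lemma~\ref{lem:web}. So only finitely many of them pass through a general point of $B_2$. Therefore the rational map $B\dashrightarrow\cH$ factors through $B_2$, as well as through $B_1$. Writing fractions in lowest terms, we see that $\Frac R_{\tau_1}\cap\Frac R_{\tau_2}=\C$. So $\cH$ is a point, and $B\to B_1\times B_2$ is surjective.

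It follows that the map
\[
\pi=(x_1,\dots,x_n):Y\to\Spec R_{\tau_1}\times\Spec R_{\tau_2}=\C^n
\]
is dominant and generically finite. Set $j=dx_1\wedge\dots\wedge dx_n/\sigma\in R$. The chain rule gives $f^*j\cdot J=j\,J'J''$ with $J'\in R_{\tau_1}$ and $J''\in R_{\tau_2}$. If a prime element lies in $R_{\tau_i}$, so does its norm, and so does the equation of the image of its zero locus. Hence the prime factors of $j$ outside $R_{\tau_1}\cup R_{\tau_2}$ define a finite set of divisors stable under preimages. This set must be empty. The set of divisors contracted by $\pi$ is empty for the same reason. Finally, a prime element of $R_{\tau_i}$ stays prime in $R$, so $\pi$ is unramified along its zero locus.

We conclude that $j$ is a unit, so the tangent sheaf of $Y$ is free. By the graded case of the Lipman--Zariski conjecture~\cite{Hoc}, $Y$ is smooth.
\end{proof}

\section{The cotangent algebra}\label{sec:cotangent}

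In this section and the next, $(Y,T,f)$ is a maximal admissible data, $T=\C^*$, and no $T$-stable prime divisor is totally invariant. In particular $n\ge2$.

\subsection{Definitions}

Let $\cP$ be the ring of regular functions on $T^*U$, and $\K$ its fraction field. Denote by $\lambda$ the Liouville form and by $\om=d\lambda$ the symplectic form. We abbreviate $A_{\om^n}$ to $A_\om$.

The ring $\cP=\bigoplus\cP_{a,j}$ is bigraded by the \emph{degree} $a\ge0$ along the fibres and by the \emph{weight} $j\in\Z$ under $T$. Its part $\cP_1$ of degree one is the module of vector fields on $Y$. It contains the Euler field $\vartheta\in\cP_{1,0}$, which vanishes nowhere on $U$. The forms $\lambda$ and $\om$ have degree one and weight zero. We call a valuation of $\K$ \emph{bihomogeneous} if it is invariant under both $\C^*$-actions. Adding $sa+tj$ to such a valuation adds $ns$ to $A_\om$.

Fix homogeneous generators $\eta_i$ of $\cP_1$, ordered so that $c=\sigma(\eta_1,\dots,\eta_n)\in R$ is non-zero. Then
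\begin{equation}\label{eq:frame}
c^a\cP_a\subset R[\eta_1,\dots,\eta_n],\qquad \om^n=\pm\, n!\,c^{-1}\sigma\wedge d\eta_1\wedge\dots\wedge d\eta_n .
\end{equation}

The map $f$ induces a rational self-map of $T^*U$, hence an endomorphism $f^*$ of $\K$ of degree $d$. It preserves $\lambda$ and the degree, and it multiplies weights by $q$. We define $e_i$ and $\Tr_k$ on $\K$ as before. For $H\in\cP$, the values of the $e_i(H)$ at a general covector $(y,\alpha)$ are the symmetric functions of the numbers $H(x,f^{k*}\alpha)$, $x\in f^{-k}(y)$. They are locally bounded outside a set of codimension two, so
\begin{equation}\label{eq:integral}
H\in\cP_{a,j}\ \Longrightarrow\ e_i(H)\in\cP_{ia,\,ij/q^k}.
\end{equation}
In particular $\cP$ is integral over $f^{k*}\cP$. Finally $\K=K\otimes_{f^{k*}K}f^{k*}\K$. Hence valuations of $K$ and of $f^{k*}\K$ that agree on $f^{k*}K$ have a common extension to $\K$.

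\subsection{Functions of negative weight}

For a prime divisor $D\subset Y$, we also write $\ord_D$ for the order along its preimage in $T^*U$.

\begin{lem}\label{lem:pole}
There are a $T$-stable prime divisor $D$, an integer $l\ge1$ and $\kappa>0$ with the following property. For every $\eps>0$ there is $H\in\cP_{a,j}$ with $j\le\eps a$ and $\ord_D(f^{l*}H)<-\kappa a$.
\end{lem}

\begin{proof}
For a $T$-stable prime divisor $D'$, let $m(D')$ be the minimum, over its infinite backward orbits, of the product of the ramification indices. This is finite. Indeed $D'$ is not totally invariant, so it has a non-periodic iterated preimage, whose backward orbits meet each ramification divisor at most once. If $m(D')>1$, then $f^k$ is ramified along all preimages of $D'$ for $k\gg0$. By~\eqref{eq:Delta}, $D'$ then has coefficient at least $1/2$ in $\Delta_k$. As $\deg\Delta_k$ is bounded, $m(D')=1$ with finitely many exceptions.

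Let $D$ be a component of $\{J=0\}$. We claim that for some $l$, the ramification index $e$ of $f^l$ along $D$ exceeds $m=m(f^l(D))$. If the orbit of $D$ is infinite, or ends in an unramified cycle, we can achieve $m=1$. If it ends in a ramified cycle, then $e\to\infty$ while $m$ stays bounded.

Choose $\kappa>0$ with $1+n\kappa<e/m$. The valuation $w=\ord_D+\kappa a$ has $A_\om(w)=1+n\kappa$. Suppose the conclusion fails for some $\eps$, so that $w\circ f^{l*}\ge0$ on $\cP_{a,j}$ whenever $j\le\eps a$. Let $(D_k)$ be a backward orbit of $f^l(D)$ computing $m$. Choose a valuation $w'$ of $\K$ with $w'\circ f^{k*}=w\circ f^{l*}$ and $w'|_K=s\ord_{D_k}$. Then $s\ge e/m$. For $k\gg0$, \eqref{eq:integral} gives $w'(\eta_i)\ge0$ for all $i$. So $w'$ is centered on $T^*U$, over the generic point of $D_k$. Therefore $A_\om(w)=A_\om(w')\ge s$, a contradiction.
\end{proof}

\begin{prop}\label{prop:big}
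The ring $\cP$ contains a non-zero bihomogeneous element $H_-$ of negative weight.
\end{prop}

\begin{proof}
Suppose not. Let $D=\{b=0\}$, $l$ and $\kappa$ be as in Lemma~\ref{lem:pole}. Fix $\eps>0$, and let $N(a)$ be the dimension of $W_a=\bigoplus_{j\le\eps a}\cP_{a,j}$. Then $1\le N(a)=O(a^{2n-1})$, by~\eqref{eq:frame}.

A non-zero element of $W_a$ is divisible by $b$ at most $\eps a$ times. Each graded piece of the $b$-adic filtration of $W_a$ embeds in the first one. So there is a subspace $V\subset W_a$ of dimension at least $N(a)/(\eps a+1)$ whose non-zero elements have $\ord_D=0$.

Let $H$ be given by Lemma~\ref{lem:pole}, of degree $a_0$, and write $\ord_D(f^{l*}H)=-r$. For $a$ divisible by $a_0$, consider the functions
\[
(f^{l*}H)^i\,\vartheta^{a-ia_0}\,b^s,\qquad 1\le i\le a/a_0,\quad 0\le s<r .
\]
There are at least $\kappa a$ of them, and their orders along $D$ are distinct. Their products with $V$ thus span a space $V'$ of dimension at least $\kappa a\dim V$. The elements of $V'$ are integral over $f^{l*}\cP$. They have degree $2a$ and weights at most $(q^l+1)\eps a+O(1)$.

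Let $b_1,\dots,b_{d^l}\in R$ be a homogeneous basis of $K$ over $f^{l*}K$. For $a\gg0$, the map $G\mapsto(\Tr_l(b_iG))_i$ embeds $V'$ in $W_{2a}^{\oplus d^l}$. Hence
\[
N(2a)\ge\frac{\kappa}{2\eps d^l}\,N(a)
\]
for all large multiples $a$ of $a_0$. Neither $\kappa$ nor $l$ depends on $\eps$. For small $\eps$ this contradicts $N(a)=O(a^{2n-1})$.
\end{proof}

\subsection{Finite generation}

Let $\K_0\subset\K$ be the subfield of bidegree $(0,0)$.

\begin{lem}\label{lem:klt}
Let $w$ be a bihomogeneous valuation that is non-trivial on $\K_0$ and non-negative on every $\cP_{a,0}$. Then $A_\om(w)>0$.
\end{lem}

\begin{proof}
We may assume $A_\om(w)<\infty$. After adding a multiple of the weight, $v=w|_K$ lies in $\cV$ and $v(\frm)=0$. A power of any $H\in\cP_{a,j}$ can be brought to weight zero, on multiplying by a power of $H_-$ or of a homogeneous element of $\frm$ of value $0$. It follows that $w(H)\ge-C\max(j,0)$.

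Let $F^ku=v$, and extend $u$ to a valuation $w'$ with $w'\circ f^{k*}=q^kw$. By~\eqref{eq:integral} we have $w'(\eta_i)\ge-C'$, with $C'$ independent of $k$ and $u$. By (L1), (L2) and~\eqref{eq:frame},
\[
q^kA_\om(w)=A_\om(w')\ge A(u)-u(c)-nC' .
\]
If $v$ is non-trivial, Corollary~\ref{cor:backward} makes the right hand side positive.

If $v$ is trivial, so is $u$. Each $f^{k*}\eta_i$ is a $K$-linear combination of $\eta_1,\dots,\eta_n$, so $q^kw(\eta_i)\ge-C'$ for all $k$. Thus $w$ is a non-trivial valuation centered on the smooth variety $T^*U$, and $A_\om(w)>0$.
\end{proof}

\begin{thm}\label{thm:fg}
The algebra $\cP$ is finitely generated. The variety $Z=\Spec\cP$ is klt, and the complement of $T^*U$ in $Z$ has codimension at least two.
\end{thm}

\begin{proof}
We first show that a single degree suffices in Lemma~\ref{lem:klt}. Let $X_0$ be a smooth projective model of $\K_0$. Write $\om^n=\vartheta^n\,\theta\wedge\frac{d\vartheta}\vartheta\wedge\frac{dz}z$, where $z\in K$ has weight one and $\theta$ is a rational form on $X_0$. By~\eqref{eq:frame} there is a divisor $L$ with $\vartheta^{-a}\cP_{a,0}\subset H^0(X_0,aL)$ for all $a$. We may assume $G=\ddiv\theta+nL\ge0$. Let $\frb_a$ be the base ideals of these linear systems. Lemma~\ref{lem:klt} says that
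\[
A_{X_0}(w)+w(G)>n\,w(\frb_\bullet)
\]
for every non-trivial valuation $w$ of $\K_0$. By~\cite[Corollary 6.9 and Theorem 7.3]{JM}, the infimum of $(A_{X_0}(w)+w(G))/w(\frb_\bullet)$ is attained, and it is the supremum over $a$ of the corresponding infima for $\frb_a^{1/a}$. So for some $a$ the displayed inequality holds with $w(\frb_a)/a$ in place of $w(\frb_\bullet)$.

Take a basis of this $\cP_{a,0}$, together with $H_-$ and the $\eta_i$. Let $h_1,\dots,h_N$ be powers of these elements of a common degree $m$. Then $A_\om(w)>0$ for every non-trivial bihomogeneous $w$ that is non-negative on $R$ and on the $h_i$. We have just proved this when $w$ is non-trivial on $\K_0$. Otherwise $w=sa+tj$ with $t\ge0$, and $w(H_-)\ge0$ forces $s>0$.

Let $P\to Y$ be a $T$-equivariant projective morphism from a smooth variety, equal over $U$ to the bundle of lines in $T^*U$. We choose it so that the preimage of $Y\setminus U$ is a simple normal crossing divisor $\sum E_i$, and so that $[h_1:\dots:h_N]$ is a morphism on $P$. Let $mL'$ be the pull-back of the hyperplane class. The form $\om^n$ gives $K_P+nL'\sim_\Q\sum d_iE_i$. Here $1+d_i=A_\om(w_i)$, where $w_i$ is the bihomogeneous extension of $\ord_{E_i}$ with $\min_kw_i(h_k)=0$. So $d_i>-1$.

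Choose rational $c_i\in(0,1)$ with $c_i+d_i>0$, a rational $\eps>0$, and a general effective $G'\sim_\Q(n+\eps)L'$. The pair $(P,G'+\sum c_iE_i)$ is klt, and its log canonical divisor is $\Q$-linearly equivalent to $\eps L'+\sum(c_i+d_i)E_i$. By~\eqref{eq:frame}, the elements of $\cP_a$, seen as sections of $aL'$, have poles of order $O(a)$ along the $E_i$. So for small $\eps$, the algebra $\cP$ and the log canonical ring of this pair over $Y$ have a common Veronese subring. The latter ring is finitely generated by~\cite[Theorem 1.2]{BCHM}. Since $\cP$ is a domain, it is finitely generated too.

The variety $Z$ is normal and has the same regular functions as its open subset $T^*U$. So the complement contains no divisor, and $\om^n$ trivializes $K_Z$. The exceptional divisors of an equivariant log resolution of $Z$ have $A_\om>0$ by the above. Hence $Z$ is klt.
\end{proof}

\section{Geometry of the negative weights}

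We keep the assumptions of Section~\ref{sec:cotangent}. Let $C\subset Z$ be the common zero locus of the functions of negative weight.

\begin{thm}\label{thm:ample}
For general $y\in U$, the cone $C\cap T^*_yU$ is reduced to the origin.
\end{thm}

\begin{proof}
Suppose not. Among the components of $C$ dominating $Y$, let $C_1$ have maximal dimension $n+r$. Then $1\le r\le n-1$, by Proposition~\ref{prop:big}. By~\eqref{eq:integral}, the pull-back under $f$ of a covector of $C$ at a general point lies in $C$. So these components of maximal dimension are permuted by the symplectic map induced by $f$. After iterating, $C_1$ equals its own preimage over a dense open subset of $Y$.

\step{1} \emph{The variety $C_1$ is coisotropic.}

Let $I_j$ be the ideal generated by the functions of weight at most $-j$. For $j$ sufficiently divisible we have $I_{2j}=I_j^2$. Choose $g_1,\dots,g_{n-r}$, sums of functions of weight at most $-j$, that generate a reduction of $I_j$ at the generic point of $C_1$. Their Poisson brackets lie in $I_j^2$. Let $w$ be a Rees valuation of this reduction. Let $z_1,\dots,z_{n+r}\in\cP$ restrict to a transcendence basis on $C_1$. Then the $dg_i/g_i$ and the $dz_k$ form a basis of the log lattice of $w$. In this basis, write the matrix of $\om$ and its inverse as
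\[
\begin{pmatrix}a&b\\-b^t&e\end{pmatrix},\qquad\begin{pmatrix}x&*\\y&*\end{pmatrix}.
\]
The blocks $a$ and $b$ have positive order, and $e$ reduces to the matrix of $\om|_{C_1}$. The block $x$ has entries $\pm\{g_i,g_k\}/g_ig_k$, so it has non-negative order.

From $by=1-ax$ we see that $y\xi$ has negative order for every vector $\xi$ of order zero. On the other hand $ey\xi=b^tx\xi$ has positive order. So the image of $y$ has dimension $n-r$, and its reduction lies in the kernel of $\om|_{C_1}$. As $n-r$ is the codimension of $C_1$, this proves the assertion.

\step{2} \emph{The characteristic leaves of $C_1$ project to a web.}

The functions on $C_1$ have non-negative weights, so the action of $T$ extends to a morphism $\C\times C_1\to Z$. Its restriction $\psi$ to $\{0\}\times C_1$ is the map given by the functions of weight zero. By Kebekus' theorem~\cite{Keb}, reflexive forms on a klt variety have a functorial pull-back under arbitrary morphisms from smooth varieties. The pull-back of $\lambda$ to $\C\times(C_1)_{\rm reg}$ is thus regular. It is invariant under the scalings of $\C$, so it comes from the second factor. Comparing its restrictions at $0$ and $1$, we see that $\lambda|_{C_1}$ is generically the pull-back of a form on $\psi(C_1)$.

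Hence the general fibres of $\psi$ are tangent to the kernel of $\om|_{C_1}$. Conversely, the Hamiltonian field of a function of weight zero preserves $I_1$, so it is tangent to $C_1$. Such a function is therefore constant along this kernel. So the general characteristic leaves of $C_1$ are the components of the general fibres of $\psi$. They are algebraic, $T$-stable and of dimension $n-r$.

At a general point, $C_1$ is transverse to the Lagrangian fibres of $T^*U\to U$. So the leaves project to cones of dimension $n-r$ in $Y$. These define an $f$-invariant covering family $\cH$ of subvarieties of $X=\Proj R$. By Lemma~\ref{lem:web}, $\dim\cH=r$. Thus $K'=K\cdot\C(\cH)\subset\C(C_1)$ is a finite extension of $K$.

Let $\kappa_1,\dots,\kappa_r$ be a transcendence basis of $\C(\cH)$. Since $\lambda$ vanishes on the leaves, we have
\[
\lambda|_{C_1}=\sum t_i\,d\kappa_i,\qquad\C(C_1)=K'(t_1,\dots,t_r).
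\]
The leaves are given by $(\kappa,t)=\text{const}$. So the functions of weight zero on $C_1$ are algebraic over $\C(\kappa,t)$.

Observe that $r\le n-2$. Otherwise the cones would be $T$-orbits, and $C_1$ would be the divisor $\{\vartheta=0\}$. Then $H_-$ would be divisible by every power of $\vartheta$.

\step{3} \emph{The extension $K'/K$ is unramified over the divisors of $Y$.}

The geometric generic fibre of $C_1\to Y$ is the union of the conjugates of the space spanned by the $d\kappa_i$. We call these subspaces of $\Omega_K\otimes\overline K$ the \emph{branches}. The field $K'$ is the field of definition of one of them, and $f^*$ induces a bijection of the set of branches. So if $K'$ is ramified over $D$, it is ramified over $f(D)$. If the assertion fails, we may thus assume, after iterating, that $K'$ is ramified over a $T$-stable prime divisor $D$ with $f(D)=D$.

For a prime divisor $D'$, extend $\ord_{D'}$ to a valuation $\bar v$ of $\overline K$. Let $\delta(\cF,\cF')\in[0,\infty)$ be the order to which two distinct branches agree in the Grassmannian of the log lattice. The finite set of these numbers for $D'$ is obtained from the one for $f(D')$ on multiplying by the ramification index of $f$ along $D'$.

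Over $D$, some element $\gamma$ of the inertia group moves a branch $\cF$. It acts trivially on the reduction of the log lattice, so $\delta(\cF,\gamma\cF)>0$. As $f(D)=D$, it follows that $f$ is unramified along $D$. Embed $K'$ in $\overline K$ so that $\cF$ is spanned by the $d\kappa_i$. We claim that one of the following holds.
\begin{itemize}
\item[(i)] $\delta(\cF,\gamma\cF)>0$, and $\cF$ contains an element of the log lattice with non-zero residue.
\item[(ii)] $\delta(\cF,\gamma\cF)>1$.
\end{itemize}
If $\bar v(\kappa)\ne0$ for some non-zero $\kappa\in\C(\cH)$, then $d\kappa/\kappa$ gives (i). Otherwise, consider the covector $\alpha=\sum t_id\kappa_i$ and the Gauss extension of $\bar v$ to $\overline K(t)$. At $\alpha$, the functions of negative weight vanish, and those of weight zero have non-negative order. As $\cP$ is finitely generated, those of weight $j>0$ have order at least $-C'j$. By~\eqref{eq:integral}, the values of the $\eta_i$ on $f^{k*}\alpha$ have order at least $-O(q^{-k})$.

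Since $f^k$ is \'etale at the generic point of $D$, letting $k\to\infty$ shows that $\alpha$ has no pole with respect to $\Omega^1_Y$. Let $x$ be an equation of $D$. The Puiseux expansions of the $\kappa_i$ in $x$ then contain no exponent in $(0,1)$. Only non-integral exponents occur in $\gamma\kappa_i-\kappa_i$, so this difference has order greater than $1$. The $d\kappa_i$ have independent reductions, because $\bar v$ is trivial on $\C(\cH)$. This gives (ii).

Both properties are inherited by a pair of branches over any iterated preimage of $D$. There are infinitely many such preimages, since $D$ is not totally invariant. Among them is a divisor $\{x=0\}$ over which all branches are unramified and have distinct reductions with respect to $\Omega^1_Y$.

Complete $x$ to local coordinates $(x,y)$. Write a generator of the Pl\"ucker line of a branch, primitive in $\Omega^r_Y$, as $dx\wedge\beta+\beta'$, where $\beta$ and $\beta'$ involve only the $dy_i$. If $x$ does not divide $\beta'$, then this generator $x\frac{dx}x\wedge\beta+\beta'$ is primitive in the log lattice, with zero residue. Knowing it to order greater than $1$ determines $\beta$ and $\beta'$ modulo $x$. If $x$ divides $\beta'$, the primitive generator is $\frac{dx}x\wedge\beta+\beta'/x$, and its reduction determines $\beta$ modulo $x$. So under either (i) or (ii), the two branches have the same reduction with respect to $\Omega^1_Y$. This is a contradiction.

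\step{4} \emph{Conclusion.}

As $U$ is simply connected, $K'=K$. So $\cH$ is the base of an $f$-equivariant rational fibration of $X$. By Lemma~\ref{lem:web}, $f$ lifts to the normalization $\widehat X$ of its graph, and the lift multiplies an ample class by $q$. An exceptional prime divisor $E$ of $\widehat X\to X$ would satisfy $f^{k*}E=q^kE$ for some $k$. Corollary~\ref{cor:nodiv} rules this out.

Since $R$ is factorial, $X$ is $\Q$-factorial of Picard number one. Hence $\widehat X=X$, and $X\to\cH$ is a surjective morphism. This is absurd, because $0<r<n-1=\dim X$.
\end{proof}

\section{The Main Theorem}

\subsection{Proof of Theorem~\ref{thm:smooth}}

We argue by induction on $n$, the case $n=0$ being trivial. We may assume the data is maximal. By Proposition~\ref{prop:reduction}, we may assume we are in the situation of Section~\ref{sec:cotangent}.

\step{1} \emph{The fibre of $Z\to Y$ over $0$ has dimension at most $n$.}

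By Theorem~\ref{thm:ample}, there are finitely many bihomogeneous functions $H_k$ of negative weight and a homogeneous $c_1\in R$ such that each $c_1\eta_i$ is integral over the $R$-algebra generated by the $H_k$. Choose $\tau>0$ such that the weight of each $H_k$ is at most $-\tau$ times its degree. Write $\lambda$ in the frame dual to $\eta_1,\dots,\eta_n$ and clear denominators. We find a homogeneous $c_2$ such that $\lambda$ is a finite sum of terms $(g\eta_i/c_2)\,dg'/g'$. Here $g,g'\in R$ are homogeneous, and $g\eta_i/c_2$ has weight zero.

Let $w$ be a bihomogeneous divisorial valuation that is non-negative on $\cP$ and positive on $\frm$. Rescale it so that $w|_K=\deg+v$, with $v\in\cV$ and $v(\frm)=0$. The valuation $w-j$ is non-negative on $R$, and on each $H_k$ it is at least $\tau$ times the degree. So it is at least $\tau$ on $c_1\eta_i$. It agrees with $w$ in weight zero. Hence the log order of $\lambda$ at $w$ is at least $\tau-v(c_1c_2)$.

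By Corollary~\ref{cor:backward}, there are $k$ and $u$ with $F^ku=v$ and $u(c_1c_2)<\tau$. Extend $\deg+u$ to a valuation $w'$ with $w'\circ f^{k*}=q^kw$. It is bihomogeneous, and it is non-negative on $\cP$ by~\eqref{eq:integral}. The previous estimate shows that $\lambda$ has positive log order at $w'$. Since $f^*\lambda=\lambda$, it also has positive log order at $w$.

Now let $\Phi$ be a component of the fibre. Choose an equivariant resolution of $Z$ containing a prime divisor $E$ with image $\Phi$. As $Z$ is klt, reflexive forms on $Z$ extend to this resolution~\cite[Theorem 1.4]{GKKP}. We have shown that $\lambda|_E=0$, so $\om|_E=0$.

On the smooth locus of $Z$, multiplication by $\om$ is an isomorphism from $(n-1)$-forms to $(n+1)$-forms. Thus for any $G_0,\dots,G_n\in\cP$, we have $dG_0\wedge\dots\wedge dG_n=\om\wedge\beta$ for a reflexive form $\beta$. This restricts to zero on $E$. So any $n+1$ functions on $\Phi$ are algebraically dependent.

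\step{2} \emph{The tangent sheaf of $Y$ is free at $0$.}

By Step 1 there are $h_1,\dots,h_n\in\cP$, of the same degree $m\ge1$, with no common zero on the fibre of $\Proj\cP\to Y$ over $0$. By properness the same holds over an affine neighborhood $O$ of $0$. So $h=(h_1,\dots,h_n)$ is a finite map $T^*_yU\to\C^n$ for every $y\in U\cap O$.

Let $\mathcal M$ be the space of finite homogeneous maps $\C^n\to\C^n$ of degree $m$. It is affine, being the complement of the resultant hypersurface. The group $\GL_n$ acts on it by precomposition. The stabilizers are finite, so all orbits are closed. The map $h$ defines an equivariant morphism from the frame bundle of $T^*(U\cap O)$ to $\mathcal M$. The induced morphism from $U\cap O$ to the affine variety $\mathcal M/\GL_n$ extends to $O$ by normality.

By Luna's slice theorem~\cite{Lun}, over an analytic neighborhood of the image of $0$, the space $\mathcal M$ maps equivariantly to $\GL_n/\Gamma$ for a finite group $\Gamma$. So the structure group of $T^*U$ reduces to $\Gamma$ on the intersection of $U$ with a small weighted ball around $0$. This intersection is homotopy equivalent to $U$, hence simply connected. The bundle is therefore trivial on it.

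The tangent sheaf is reflexive, so it is free at $0$. By~\cite{Hoc}, $Y$ is smooth. \qed

\subsection{Proof of Theorem~\ref{thm:A}}

We may assume $\dim Y\ge2$. The fundamental group $G$ of $Y_{\rm reg}$ is finite~\cite{Bra}. Let $V\to Y$ be the corresponding cover. It is \'etale in codimension one, and $V$ is of klt type. The $\C^*$-action lifts to $V$ after an isogeny, and the lift commutes with $G$. We reparametrize it to be effective.

The group $\Cl(V)$ is finitely generated. It has no torsion, since $V_{\rm reg}$ is simply connected. The Cox ring $\widehat R$ of $V$ is finitely generated, factorial and klt~\cite{BCHM,GOST,BM}. Put $\widehat Y=\Spec\widehat R$. Then $V$ is the quotient of $\widehat Y$ by the torus $T'$ with character group $\Cl(V)$. Outside a set of codimension two, $\widehat Y$ is a principal $T'$-bundle over $V_{\rm reg}$. So $\pi_1(\widehat Y_{\rm reg})$ is a finitely generated abelian group. It has no non-trivial finite cyclic quotient, because $\widehat R$ is factorial with only constant units. Hence it is trivial.

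Let $M$ be the group of $\C^*$-stable Weil divisors on $V$, modulo the divisors of invariant rational functions. It is an extension of $\Cl(V)$ by $\Z$. The ring $\widehat R$ is $M$-graded, with $\widehat R_0=\C$. Let $T\supset T'$ be the corresponding torus. The degree of a divisor with respect to the grading of $V$ is a linear form on $M$, positive on the non-zero effective classes. So the weight cone contains no line.

\smallskip

Assume (a). The map $f$ lifts to a homogeneous finite self-map of $V$, since removing a set of codimension two from $V_{\rm reg}$ keeps it simply connected. Pull-back of divisors defines an injective endomorphism $\phi$ of $M$, and a lift $\hat f$ with $\hat f^*\widehat R_\chi\subset\widehat R_{\phi(\chi)}$. This lift is finite. Indeed it is finite outside sets of codimension two, where it is an isogeny on the fibres, and characteristic polynomials extend across these sets.

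Hence $\phi$ permutes the extremal rays of the weight cone. After iterating, it fixes each of them. It multiplies degrees by $q$, so $\phi=q\cdot\mathrm{id}$. Thus $(\widehat Y,T,\hat f)$ is an admissible data. By Theorem~\ref{thm:smooth}, $\widehat Y$ is an affine space with a diagonal action of $T$. So $V$ is toric, and $Y=V/G$.

\smallskip

Assume (b). Then $V$ is toric, so $\widehat R$ is a polynomial ring. The lifts of the elements of $G$ to $\widehat Y$ that normalize $T'$ form an extension $\widehat G$ of $G$ by $T'$. This group normalizes $T$. Choose a finite subgroup $G_0$ with $\widehat G=T'G_0$, and coordinates in which $T$ and $G_0$ act linearly. Then $G_0$ permutes the $T$-weight spaces of $\widehat Y$.

Let $W$ be one of them, with stabilizer $G_W\subset G_0$, and let $q\equiv1\bmod|G_0|$ be large. For $x\in W\setminus\{0\}$, let $W_x$ be the eigenspace containing $x$ for the stabilizer of the line $\C x$. By interpolation and averaging, the values at $x$ of the $G_W$-equivariant homogeneous maps $W\to W$ of degree $q$ fill $W_x$. There are finitely many spaces $W_x$, and the lines in $W_x$ depend on $\dim W_x-1$ parameters. So a general such map vanishes only at the origin.

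Choose one map for each $G_0$-orbit of weight spaces, and transport it by $G_0$. The product is a finite self-map of $\widehat Y$ that commutes with $G_0$ and multiplies $T$-weights by $q$. It descends to the required map of $Y$. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
By~\cite[\S3--4]{Mor}, we can embed $(Y,0)$ in some $(\C^N,0)$ so that $g$ extends to a contraction in Poincar\'e--Dulac normal form, with eigenvalues $\zeta_i$. Moreover the ideal of $Y$ is generated by polynomials that are homogeneous when $x_i$ is given the multiplicative weight $\zeta_i$. So $(Y,0)$ is the germ of a klt affine variety $\Spec\bigoplus_\zeta R_\zeta$, where $R_\zeta$ is the generalized $\zeta$-eigenspace of $g^*$ on $\cO_{Y,0}$.

The relation $f\circ g=g^q\circ f$ gives $f^*R_\zeta\subset R_{\zeta^q}$. Approximating $-\log|\cdot|$, we find a homomorphism from the group generated by the $\zeta_i$ to $\Z$ that is positive on each $\zeta_i$. Theorem~\ref{thm:A} applies to the resulting grading.
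\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
(a) The cone $Y=\Spec\bigoplus_jH^0(X,jH)$ is of klt type, and $f$ lifts to a map as in Theorem~\ref{thm:A}. In the proof of that theorem we saw that $V$ is toric, with $\C^*$ acting through its torus. So $X'=(V\setminus\{0\})/\C^*$ is a projective toric variety, and $X=X'/G$. The map $Y\setminus\{0\}\to X$ is smooth, and $V\to Y$ is \'etale in codimension one. Hence $X'\to X$ is \'etale in codimension one.

(b) By the main theorem of~\cite{Yos21}, some cover of $X$ that is \'etale in codimension one is of Fano type over its Albanese variety. Under our assumption this cover is $X$ itself, and its Albanese variety is a point. So (a) applies, and the group acts trivially.
\end{proof}

\end{document}
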